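\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bfG}{{\mathbf G}}
\newcommand{\bfJ}{{\mathbf J}}
\newcommand{\bfR}{{\mathbf R}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\LL}{\operatorname{L}^0}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

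\begin{document}

\title{Super-Rigidity and arithmeticity for cocycles of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Zariski dense cocycles of probability measure preserving actions of
product groups with values in finitely generated linear groups of characteristic zero:
such a cocycle comes either from one factor or from an arithmetic lattice.
The main tool is a measure rigidity theorem, valid for an arbitrary discrete subgroup,
which requires neither entropy nor integrability.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns ergodic actions of direct products and their cocycles into countable linear groups.
Let $T=T_1\times\cdots\times T_n$ be a product of locally compact second countable (lcsc) groups,
acting ergodically on a standard probability space $X$ and preserving the measure.
Put $T_i'=\prod_{j\ne i}T_j$, and let $y_i:X\to Y_i$ be the ergodic decomposition of the $T_i'$-action.
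Thus $Y_i$ is an ergodic $T_i$-space.
A cocycle \emph{comes from the factor $T_i$} if it is cohomologous, within its target group,
to one of the form $(t,x)\mapsto c_i(t_i,y_i(x))$.
By a \emph{simple group} we mean a connected, adjoint, absolutely simple algebraic group $\bfG$.
Its Lie algebra is denoted $\fg$.

\begin{defn}\label{def:main}
Let $\bfG$ be a simple group over a complete separable field $k$ with a non-trivial absolute value.
A cocycle $a:T\times X\to\bfG(k)$ is \emph{bounded} if there is an $a$-equivariant measurable field of norms on $\fg(k)$.
It is \emph{non-elementary} if it is not bounded and its algebraic hull is $\bfG$; the latter means that every
$a$-equivariant measurable map from $X$ to the $k$-points of a $k$-$\bfG$-variety takes values in the $\bfG$-fixed points.

Let $\bfG$ be a simple group over a finitely generated field $K$.
A cocycle $c:T\times X\to \bfG(K)$ is \emph{Zariski dense} if it is non-elementary over some completion of $K$,
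and is either bounded or non-elementary over each of the others.
\end{defn}

For a simple group $\bfG_0$ over a number field $F$ and a finite set of places $S$ we write
$G_v=\bfG_0(F_v)$ and $G_S=\prod_{v\in S}G_v$.
We denote by $G_v^+$ the identity component of $G_v$ if $v$ is archimedean, and the subgroup generated by the unipotent elements
if $v$ is non-archimedean and $G_v$ is non-compact. It is open, normal and of finite index.

\begin{theorem}[Super-Rigidity and arithmeticity for cocycles]\label{thm:main}\hfill{}\\
Let $\bfG$ be a simple group over a finitely generated field $K$ of characteristic $0$,
and let $\Lambda<\bfG(K)$ be a finitely generated subgroup.
Let $c:T\times X\to\Lambda$ be a Zariski dense cocycle. Then one of the following holds.
\begin{enumerate}
\item The cocycle $c$ comes from one of the factors $T_i$.
\item There are a number field $F\subset K$, an $F$-form $\bfG_0$ of $\bfG$, a finite set $S$ of places of $F$
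containing the archimedean ones, and an $S$-arithmetic subgroup $\Lambda_0<\bfG_0(F)$ contained in $\Lambda$,
such that $c$ is cohomologous to a cocycle $c_0:T\times X\to\Lambda_0$ of the following form.

There is a partition $S=S_0\sqcup S_1\sqcup\dots\sqcup S_n$, in which $S_0$ consists of archimedean places and
at least two of $S_1,\dots,S_n$ are non-empty.
There are cocycles $a_i:T_i\times Y_i\to G_{S_i}$ with non-elementary coordinates and a measurable map $\Phi:X\to G_S/C$,
where $C<G_{S_0}$ is a maximal compact subgroup, such that
\[
	\Phi(tx)=c_0(t,x)\,\Phi(x)\prod_{i=1}^n a_i(t_i,y_i(x))^{-1}.
\]
Given $(y_1,\dots,y_n)$, the conditional distribution of $\Lambda_0\Phi(x)$
is the image of a $G_S^+$-invariant probability measure on $\Lambda_0\backslash G_S$.
\end{enumerate}
\end{theorem}

The theorem is proved in \S\ref{sec:main}.
The groups $T_i$ and the action are arbitrary: we assume no irreducibility, mixing, spectral gap or property (T).
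The cocycle need not be integrable, and its range may be very small.
For instance, the second alternative occurs for the action of a product of two Schottky groups
on $\PGL_2(\mathbb Z[\sqrt2])\backslash\PGL_2(\bbR)^2$.
If the action is irreducible, that is, all $Y_i$ are points, the theorem says that either $c$ is cohomologous to a homomorphism,
or $X$ has a factor $\Lambda_0\backslash G_S/C$ on which $T$ acts by translations and which accounts for $c$.

Theorem~\ref{thm:main} joins two lines of work descending from Margulis \cite{Margulis}.
For lattices in products, Bader and Furman \cite[Theorem~1.2]{BF} proved super-rigidity over all complete valued fields,
and they pointed out that their result has a cocycle version.
For irreducible actions this version is in \cite{AREA}; see also Furman--Monod \cite{FM}.
It describes a cocycle at a single place, up to cohomology in $\bfG(k)$.
Arithmeticity of the image of a lattice in a product is due to Monod \cite{Monod}, Caprace--Monod \cite{CM} and Bader--Furman--Sauer \cite{BFS}.
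On the other side, arithmeticity for cocycles with discrete targets was discovered by Zimmer \cite{Zimmer91},
and developed by Lubotzky--Zimmer \cite{LZ} and Furman \cite{Furman}.
There $T$ is a Lie group of higher rank, super-rigidity produces a homomorphism, and Ratner's theorem completes the argument.
In our setting there are no unipotent flows, and super-rigidity produces only the cocycles $a_i$, which can be quite arbitrary.

The group $T$ acts on $X\times\Lambda$ by $t(x,\lambda)=(tx,c(t,x)\lambda)$,
and $\Lambda$ acts on the space of ergodic components, the Mackey range of $c$.
Call $c$ \emph{cofinite} if the measure class of the Mackey range contains an invariant probability measure.
For such cocycles the hypothesis of Theorem~\ref{thm:main} becomes a condition on $\Lambda$ alone.
We say that a subgroup of $\bfG(K)$ is \emph{arithmetic of product type} if it is commensurable with an $S$-arithmetic
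subgroup of a form of $\bfG$ over a number field $F\subset K$, with $G_v$ non-compact for at least two $v\in S$.

\begin{cor}\label{cor:cofinite}\hfill{}\\
Let $K$ and $\bfG$ be as in Theorem~\ref{thm:main}, and let $\Lambda<\bfG(K)$ be finitely generated and Zariski dense.
If $\Lambda$ is not arithmetic of product type, then every cofinite cocycle $T\times X\to\Lambda$ comes from one of the factors.
\end{cor}

An epimorphism from a lattice $\Gamma<T$ onto $\Lambda$ gives a cofinite cocycle over $T/\Gamma$;
this is the case treated in \cite{Monod,CM,BFS}.
Another source is an action on a manifold whose lift to a Galois $\Lambda$-cover is ergodic, in the spirit of \cite{LZ}.

For countable $T$, call $c$ a \emph{measure embedding} if the $T$-action on $X\times\Lambda$ is free and has a measurable fundamental domain.
The groups $T$ and $\Lambda$ are measure equivalent if and only if there is a measure embedding for which this domain has finite measure.
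We obtain a description of arithmetic groups which mentions no ambient locally compact group.

\begin{cor}[Arithmeticity from measurable products]\label{cor:ME}\hfill{}\\
Let $K$ and $\bfG$ be as in Theorem~\ref{thm:main}, and let $\Lambda<\bfG(K)$ be finitely generated and Zariski dense.
\begin{enumerate}
\item $\Lambda$ contains an arithmetic subgroup of product type if and only if some product of two infinite countable groups
has a Zariski dense measure embedding into $\Lambda$.
\item $\Lambda$ is arithmetic of product type if and only if it is measure equivalent to a product of two infinite countable groups.
\end{enumerate}
\end{cor}

The role of Ratner's theorem is played by the next result, or rather by its slightly more general form, Proposition~\ref{prop:rigidity}.

\begin{theorem}[Measure rigidity for commuting cocycles]\label{thm:measure}\hfill{}\\
For $i=1,\dots,n$ let $M_i$ be a finite product of groups of points of simple groups over local fields of characteristic $0$,
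and let $a_i:T_i\times Y_i\to M_i$ be a cocycle with non-elementary coordinates.
Let $\Lambda<\prod M_i$ be a discrete subgroup, and let $\phi:X\to\Lambda\backslash\prod M_i$ be a measurable map with
\[
	\phi(tx)=\phi(x)\prod_i a_i(t_i,y_i(x))^{-1}.
\]
Then there are equivariant fields of closed subgroups $H_i(y_i)<M_i$, with semisimple or zero Lie algebras, such that
the conditional distribution of $\phi$ given $(y_1,\dots,y_n)$ is invariant under $\prod H_i(y_i)$
and is carried by finitely many orbits of this group.
\end{theorem}

\begin{cor}\label{cor:lattice}\hfill{}\\
In Theorem~\ref{thm:measure} assume that $n\ge2$, that each $M_i$ is the group of points of a simple group over $\bbR$,
and that $\Lambda$ projects injectively to each $M_i$.
Then every $H_i(y_i)$ is open, and $\Lambda$ is a lattice.
\end{cor}

When the $a_i$ are homomorphisms, invariant measures were classified by Benoist--Quint \cite{BQ} and Eskin--Lindenstrauss \cite{EL}.
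Their work requires no product structure, but it relies on random walks with moment conditions.
The theorems of Rudolph \cite{Rudolph}, Katok--Spatzier \cite{KS} and Lindenstrauss \cite{Lindenstrauss} exploit commutation, as we do,
and they assume positive entropy. Here that assumption is replaced by the absence of invariant measures on a projective bundle.

\subsection{Credits and disclaimers}

The argument of \S\ref{sec:splitting} adapts the algebraic gates of \cite{BF,AREA} to actions which are not irreducible.
The use of seminorms over non-local fields is taken from Bader--Duchesne--L\'ecureux \cite{BDL},
and the use of divisors at infinity from Alperin--Shalen \cite{AS}.
Deriving extra invariance from an isometric direction is an idea of \cite{Rudolph,KS}.
The principle that Zariski density keeps an invariant measure from concentrating appears, in a quantitative form, in \cite{BQ}.
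The main new step is the proof of Proposition~\ref{prop:rigidity}.

Unlike \cite{BF}, this paper is confined to characteristic $0$.
We also say nothing about cocycles which, over some completion, are unbounded and have a proper algebraic hull.

%%%%%%%%%%%%%%%%

\section{Preliminaries on algebraic cocycles}\label{sec:prelim}

All maps and fields of objects are measurable, and identities between them hold almost everywhere.
If a cocycle over an ergodic action has an equivariant map to a countable set,
then it is cohomologous to a cocycle with values in the stabilizer of a point. We use this repeatedly.

When the target of a cocycle acts continuously on a separable metrizable space $V$, the group $T$ acts continuously on $\LL(X,V)$,
the space of measurable maps with the topology of convergence in measure.
So replacing each $T_i$ by a countable dense subgroup changes neither the spaces $Y_i$ nor the equivariant maps,
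and the conclusions of Theorems~\ref{thm:main} and~\ref{thm:measure} extend from the dense subgroup to $T$ by continuity.
\emph{From now on all acting groups are countable.}

In this section $\bfG$ is a simple group over a complete separable non-trivially valued field $k$ of characteristic $0$.
We regard $\bfG$ as a subgroup of $\GL(\fg)$ and fix a maximum norm $\|\cdot\|$ on $\fg(k)$.
A set $E$ has \emph{bounded returns} for a cocycle $a$ if $\{a(\gamma,x)\mid x,\gamma x\in E\}$ is bounded.

\begin{lemma}\label{lem:bounded}
Let $a:\Gamma\times X\to\bfG(k)$ be a cocycle over a probability measure preserving action.
\begin{enumerate}
\item If the translates of countably many sets with bounded returns cover $X$, then $a$ is bounded,
and the norms may be taken ultrametric when $k$ is.
Conversely, if $a$ is bounded, there are sets with bounded returns of measure arbitrarily close to $1$.
\item If $a$ is bounded and is pulled back from an ergodic factor $Y$, then it is bounded over $Y$.
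\item If $\Gamma=P\times Q$ acts ergodically, and $a|_P$ and $a|_Q$ are bounded, then $a$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On the saturation of a set $E$ with bounded returns use the norms
$N_x(u)=\sup\{\|a(\gamma,x)u\|\mid \gamma x\in E\}$.
For the converse take the set where $r^{-1}\|\cdot\|\le N_x\le r\|\cdot\|$, with $r$ large.

(2) Let $E$ have bounded returns and measure greater than $1/2$.
The set $E'$ of those $y$ whose fiber gives $E$ measure greater than $1/2$ is not null.
If $y,\gamma y\in E'$, some $x$ over $y$ satisfies $x,\gamma x\in E$. So $E'$ has bounded returns.

(3) Let $E$ have measure greater than $1/2$ and bounded returns for both $P$ and $Q$.
The set $E'$ of $x\in E$ whose $P$-ergodic component gives $E$ measure greater than $1/2$ is not null.
Suppose $x,pqx\in E'$. The component of $x$ gives positive measure to $E\cap q^{-1}E$, so there is $s\in P$ with $sx,qsx\in E$.
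Then $a(pq,x)=a(ps^{-1},qsx)\,a(q,sx)\,a(s,x)$ is a product of three returns to $E$.
\end{proof}

We need algebraic hulls for actions which may fail to be ergodic.
Given a cocycle $a$ over a non-singular $\Gamma$-space $Z$, a \emph{section} is an equivariant map from $Z$ to the $k$-points
of a countable disjoint union of $k$-$\bfG$-varieties.

\begin{lemma}[cf.\ {\cite[Proposition~9.2.1]{Zimmer}, \cite[\S4]{BF}}]\label{lem:hull}
There is a section whose stabilizer $\bfJ(z)<\bfG$ is contained in the stabilizer of every other section.
The field $\bfJ$, called the \emph{hull} of $a$, has the following properties.
\begin{enumerate}
\item If the action and the cocycle extend to $\Gamma\times\Gamma'$, then $\bfJ$ is $\Gamma\times\Gamma'$-equivariant.
\item If $\bfJ=\bfG$, every equivariant field of $k$-subgroups takes only the values $\{e\}$ and $\bfG$.
\item $\bfJ=\{e\}$ if and only if $a$ is a coboundary.
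\end{enumerate}
\end{lemma}

\begin{proof}
Order the pairs (dimension, number of components) lexicographically and embed this order in $[0,1]$.
This assigns a size to every algebraic subgroup.
Take a sequence of sections along which the integral of the size of the stabilizer, against a fixed probability measure in the given class, tends to its infimum.
Passing to products, we may assume that the stabilizers decrease.
At each point they become constant from some index on, and the least such index is a $\Gamma$-invariant function.
Gluing, we get a section $\psi$ attaining the infimum.
Its product with another section cannot have smaller stabilizers, so $\psi$ is as required.

For (1), note that $z\mapsto a(\gamma',z)^{-1}\psi(\gamma'z)$ is a section for every $\gamma'\in\Gamma'$.
For (2), the polynomials of degree at most $d$ vanishing on the given subgroups define a section with values in Grassmannians.
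It is $\bfG$-fixed for every $d$, so the subgroups are normal.
For (3), recall that $\bfG(k)$-orbits in $k$-points of varieties are locally closed \cite[Proposition~2.1]{BF}, and so admit a Borel transversal.
If $\bfJ=\{e\}$, write uniquely $\psi(z)=g(z)\psi_0(z)$ with $\psi_0(z)$ in the transversal. Then $g(\gamma z)=a(\gamma,z)g(z)$.
Conversely, such a map $g$ is a section with trivial stabilizers.
\end{proof}

Call $k$ \emph{geometric} if it is discretely valued and its residue field is countable and of characteristic $0$.
In the rest of this section, and in the next one, $k$ is local or geometric.
Over a non-archimedean field, seminorms are understood to be ultrametric.

Let $\Sigma$ be the space of non-zero seminorms on $\fg(k)^*$ modulo positive scalars, with the topology of pointwise convergence.
It is compact and metrizable, $\bfG(k)$ acts on it continuously, and the kernel of a seminorm is a Borel function on it \cite[\S5]{BDL}.
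Sending $u$ to the seminorm $f\mapsto|f(u)|$ gives an equivariant map $\fg(k)\setminus\{0\}\to\Sigma$.

For a non-trivial $k$-irreducible representation $W$ of $\bfG$, let $I(W)$ be the space of norms on $W$ modulo positive scalars,
with the logarithm of the distortion as a metric. For our fields it is separable.
The group $\bfG(k)$ acts on it isometrically.
Since $\bfG\to\operatorname{SL}(W)$ is a closed embedding, the elements moving a given point by at most a given distance form a bounded set.

Recall that a non-singular $\Gamma$-space $B$ is \emph{metrically ergodic} if every equivariant map from $B$ to a separable metric space
with an isometric $\Gamma$-action is constant. A point is metrically ergodic.

\begin{prop}[cf.\ {\cite[\S6]{BDL}}]\label{prop:sigma}
Let $a$ be a cocycle over a probability measure preserving $\Gamma$-space $X$, and let $B$ be a metrically ergodic $\Gamma$-space.
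Assume that the hull of $a$ over $X\times B$ is $\bfG$, and that there is an equivariant map $X\times B\to\Prob(\Sigma)$.
Then $a$ is bounded.
\end{prop}

\begin{proof}
We first construct an equivariant map from $Z=X\times B$ to $\bigsqcup_W\Prob(I(W))$.
Splitting $Z$ into invariant pieces and conditioning the measures, we may assume that the given measures are carried by seminorms with $d$-dimensional kernel.
If $d=0$ they are measures on $I(\fg(k)^*)$.
If $d>0$, push them to the Grassmannian, inside $\mathbb P(\bigwedge^d\fg(k)^*)$.
The Grassmannian has no $\bfG$-fixed point, so each of its points has a non-zero component in a non-trivial irreducible summand $W$.
Splitting and conditioning again, we get an equivariant field of measures $\eta_z$ on $\mathbb P(W)$.

Suppose that $\eta_z$ charges a proper subspace. Among the charged subspaces of least dimension, those of largest mass form a finite set.
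This set is the value of a section in a symmetric power of a Grassmannian, so it is $\bfG$-fixed.
That is impossible, as $\bfG$ is connected and $W$ is irreducible.
Hence $\dim W+1$ independent $\eta_z$-distributed points almost surely form a projective frame.
A frame determines a basis up to a common scalar, and thus the class of a maximum norm.
The distribution of this class is the required measure on $I(W)$.

The Prokhorov metrics make $\LL(X,\bigsqcup_W\Prob(I(W)))$ a separable metric space with an isometric $\Gamma$-action.
By metric ergodicity our map does not depend on the coordinate in $B$.
For a ball in some $I(W)$, the set of those $x$ whose measure gives it mass greater than $1/2$ has bounded returns.
Countably many such sets cover $X$, and Lemma~\ref{lem:bounded}(1) applies.
\end{proof}

%%%%%%%%%%%%%%%%

\section{Super-Rigidity at one place}\label{sec:splitting}

For irreducible actions the next theorem is contained in \cite{AREA}.

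\begin{theorem}\label{thm:splitting}
Let $\bfG$ be a simple group over a field $k$ of characteristic $0$ which is local or geometric.
Every non-elementary cocycle $a:T\times X\to\bfG(k)$ comes from one of the factors.
\end{theorem}

\begin{proof}
Write $T=P\times Q$ with $P=T_1$ and $Q=T_1'$.
By the cocycle identity, a cocycle which is trivial on one of these groups descends to its space of ergodic components,
where it is again non-elementary.
By induction on $n$, it is therefore enough to show that $a|_P$ or $a|_Q$ is a coboundary.
Assume that neither is.
The hulls of $a|_P$ and $a|_Q$ over $X$ are $T$-equivariant.
By Lemma~\ref{lem:hull} and ergodicity, both are equal to $\bfG$.

Let $B$ be an amenable and metrically ergodic $P$-space; one exists by a theorem of Kaimanovich and Zimmer, see \cite[Theorem~3.3]{BF}.
Let $\bfJ(x,b)$ be the hull of $a|_P$ over $X\times B$.
For almost every $b$ the field $\bfJ(\cdot,b)$ is $Q$-equivariant.
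Since the hull of $a|_Q$ is $\bfG$, the field $\bfJ$ takes only the values $\{e\}$ and $\bfG$.
The set $\{\bfJ=\{e\}\}$ is $T$-invariant.
Metric ergodicity, applied to $\operatorname{L}^2(X)$, shows that it does not depend on $b$. So it is null or conull.

If it were conull, there would be a $P$-equivariant map $X\times B\to\bfG(k)$.
Using a left invariant metric on $\bfG(k)$ and metric ergodicity, we would find that this map does not depend on $b$,
making $a|_P$ a coboundary. Hence $\bfJ=\bfG$.

Amenability of $B$, applied to the weak-$*$ compact convex $P$-space of maps $X\to\Prob(\Sigma)$,
yields a $P$-equivariant map $X\times B\to\Prob(\Sigma)$.
By Proposition~\ref{prop:sigma}, $a|_P$ is bounded. In the same way $a|_Q$ is bounded.
Then $a$ is bounded by Lemma~\ref{lem:bounded}(3), a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%

\section{Measure rigidity}\label{sec:rigidity}

The data for this section are:
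\begin{itemize}
\item an ergodic probability measure preserving action of $P\times Q$ on $X$, with the ergodic decompositions
$y:X\to Y$ of $P$ and $y':X\to Y'$ of $Q$; we write $X_y$ for the $P$-ergodic components;
\item finite products $L$ and $M=\prod_v\bfG_v(k_v)$ of groups of points of simple groups, where either all the fields are local of characteristic $0$
(the \emph{local case}) or all are geometric (the \emph{geometric case});
\item a Riemannian symmetric space $D$, which is a point in the geometric case; we put $\cL=L\times D$;
\item cocycles $b:P\times Y'\to L$ and $a:Q\times Y\to M$, such that every coordinate $a_v$ of $a$ is non-elementary;
\item a countable group $\Lambda$, acting on $\cL\times M$ from the left through homomorphisms to $L$, $\operatorname{Isom}(D)$ and $M$;
\item a cocycle $c:(P\times Q)\times X\to\Lambda$ and a map $\Phi=(\ell,m):X\to\cL\times M$ with
\[
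	\Phi(pqx)=c(pq,x)\,\Phi(x)\,\bigl(b(p,y'(x)),a(q,y(x))\bigr)^{-1}.
\]
\end{itemize}
We impose the following form of discreteness: for every bounded $A\subset M$, each point of $\cL$ has a neighborhood $W$ such that
\begin{equation}\label{eq:discrete}
	\#\{\lambda\in\Lambda\mid\lambda(W\times A)\cap(W\times A)\ne\emptyset\}<\infty .
\end{equation}

Give the archimedean factors of $L$ and $M$ left invariant Riemannian metrics, and the other factors left invariant ultrametrics.
Realize $Y'$ as a Borel subset of an ultrametric Cantor set, and use the maximum metric on products.
Then $\Lambda$ acts by isometries, and $Z=\Lambda\backslash(\cL\times M)$ is a separable metric space.

Let $\mu_y$ be the distribution of $(y'(x),\Lambda\Phi(x))\in Y'\times Z$ for $x\in X_y$.
The group $M$ acts on $Y'\times Z$ by right translations. Let $H_y<M$ be the stabilizer of $\mu_y$, a closed subgroup.
For $q\in Q$ we have
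\begin{equation}\label{eq:equivariance}
	\mu_{qy}=\mu_y\,a(q,y)^{-1},\qquad H_{qy}=a(q,y)\,H_y\,a(q,y)^{-1}.
\end{equation}
Our goal is to show that $H_y$ is as large as it can be.

\begin{prop}\label{prop:rigidity}
There is a measurable map $y\mapsto m_y\in M$ such that $m(x)\in\Lambda\, m_{y(x)}H_{y(x)}$ for almost every $x\in X$.
\end{prop}

The action of $P$ will show that a lift of $\mu_y$ lives on the graph of a measurable function from $Y'\times\cL$ to $M/H_y$.
If this function had no level set of positive measure, the directions of its small increments would give an invariant measure for the action of $Q$
on a projective bundle. We prepare two lemmas.

Let $\fm=\bigoplus_v\fg_v(k_v)$, normed by the largest operator norm of $\operatorname{ad}u_v$.
In the local case $M$ is a product of real and $p$-adic Lie groups.
A closed subgroup of such a product is locally a product of Lie subgroups, one for each $p\le\infty$ \cite[Proposition~1.5]{Ratner}.
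Thus $H_y$ has a Lie algebra $\fh_y\subset\fm$, which is a direct sum of $\bbQ_p$-subalgebras, where $\bbQ_\infty=\bbR$.
Let $\fq_y$ be its orthogonal for the Killing forms of $\fm$ over the fields $\bbQ_p$.
In the geometric case put $\fh_y=0$ and $\fq_y=\fm$.
In both cases $\fq_{qy}=\Ad(a(q,y))\fq_y$. We write $\fq_y(r)$ for the closed ball of radius $r$ in $\fq_y$.

\begin{lemma}\label{lem:slice}
In the local case $\fh_y$ is semisimple or zero, and $\fm=\fq_y\oplus\fh_y$. In the geometric case $H_y$ is discrete, hence countable.
In both cases there are $r_y>0$ and a relatively compact open neighborhood $V_y$ of $e$ in $H_y$ such that
$(u,h)\mapsto\exp(u)h$ is injective on $\fq_y(r_y)\times H_y$, and $U_y=\exp(\fq_y(r_y))V_y$ is a bounded neighborhood of $e$ in $M$.
\end{lemma}

\begin{proof}
Consider the local case. An equivariant field of solvable subalgebras of $\fm$ is zero.
Indeed, the $k_v$-span of its projection to $\fg_v(k_v)$ is solvable, and it is an ideal because $a_v$ is non-elementary.
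This applies to the radical of $\fh_y$. It also applies to $\fh_y\cap\fq_y$, which is solvable by Cartan's criterion.
The last assertion now follows from the inverse function theorem.

Consider the geometric case. Let $h\in H_y$ satisfy $\|h-1\|<1$ in every coordinate. The powers of $h$ are bounded.
By Poincar\'e recurrence in $Z$ there are a point $(\ell,m)$, integers $n_j\to\infty$ and $\lambda_j\in\Lambda$ with
$\lambda_j(\ell,mh^{n_j})\to(\ell,m)$.
By \eqref{eq:discrete} we may assume that $\lambda_j$ is constant, so $h^{n_j}$ converges.
As the residue characteristic is $0$, we have $\|h^s-1\|=\|h-1\|$ for all integers $s\ne0$. Therefore $h=e$.
For $r<1$ the exponential maps the ball of radius $r$ in $\fm$ isometrically onto the open subgroup $\{\|g-1\|\le r\}$.
So we may take $r_y=1/2$ and $V_y=\{e\}$.
\end{proof}

We choose $r_y$ and $V_y$ measurably. Put $\cW=Y'\times\cL$, and let $B_\epsilon(w)$ denote its open balls.

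\begin{lemma}\label{lem:singular}
Let $\sigma$ and $\tau$ be mutually singular, locally finite Borel measures on $\cW$.
As $\epsilon\to0$, the function $\sigma(B_\epsilon(w))/\tau(B_\epsilon(w))$ tends to $0$ in measure on every set of finite $\tau$-measure.
\end{lemma}

\begin{proof}
The statement is local, so we may assume that both measures are finite.
The space $\cW$ is a product of an ultrametric space and homogeneous Riemannian manifolds.
Hence there is $N$ such that every ball of radius $\epsilon\le1$ is a union of $N$ Borel sets, within each of which all distances are less than $\epsilon$.
It follows that for every finite measure $\sigma'$
\[
	\int\frac{\sigma'(B_\epsilon(w))}{\tau(B_\epsilon(w))}\,d\tau(w)
	=\int\!\!\int_{B_\epsilon(w')}\frac{d\tau(w)}{\tau(B_\epsilon(w))}\,d\sigma'(w')\le N\sigma'(\cW).
\]
Write $\sigma=\sigma'+\sigma''$, where $\sigma'$ has arbitrarily small mass and $\sigma''$ is carried by a closed $\tau$-null set.
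For $\tau$-almost every $w$ we have $\sigma''(B_\epsilon(w))=0$ once $\epsilon$ is small. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigidity}]
Put $w(x)=(y'(x),\ell(x))\in\cW$.
Let $\tilde\mu_y$ be the sum of the $\Lambda$-translates of the distribution of $(w(x),m(x))$ for $x\in X_y$.
This measure on $\cW\times M$ is the $\Lambda$-invariant lift of $\mu_y$.
It is right $H_y$-invariant, and it transforms as in \eqref{eq:equivariance}.
By \eqref{eq:discrete}, for bounded $A\subset M$ the measure $\tilde\mu_y(\,\cdot\times A)$ on $\cW$ is locally finite.

\begin{claim}
There is a $\tilde\mu_y$-conull set in which any two points $(w,m)$ and $(w,m')$ with the same first coordinate satisfy $m^{-1}m'\in H_y$.
\end{claim}

The group $P$ acts on $Y'\times Z$ by $p(y',z)=(py',z\,b(p,y')^{-1})$, and $\mu_y$ is invariant and ergodic.
Fix a probability measure $\theta$ on $P$ with full support.
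Call $\xi\in Y'\times Z$ generic if $\frac1N\sum_{j<N}\theta^{*j}*\delta_\xi$ converges weakly to $\mu_y$.
By the ergodic theorem for Markov operators, $\mu_y$-almost every point is generic.
Right translation by $g\in M$ is a homeomorphism commuting with $P$.
So if $\xi$ and $\xi g$ are both generic, then $\mu_yg=\mu_y$. This proves the claim.

\medskip

For $x\in X_y$ and $\epsilon>0$ define a right $H_y$-invariant measure on $M$ by
\[
	\rho_{\epsilon,x}(A)=\tilde\mu_y\bigl(B_\epsilon(w(x))\times m(x)A\bigr).
\]
For $q\in Q$, the point $w(qx)$ is the image of $w(x)$ under the isometry $c(q,x)$.
With \eqref{eq:equivariance} this gives
\begin{equation}\label{eq:rho}
	\rho_{\epsilon,qx}\bigl(a(q,y)\,A\,a(q,y)^{-1}\bigr)=\rho_{\epsilon,x}(A).
\end{equation}
For almost every $x$ we have $0<\rho_{\epsilon,x}(U_y)<\infty$ for all small $\epsilon$. For these $\epsilon$ the formula
\[
	\kappa_{\epsilon,x}(E)=\rho_{\epsilon,x}(\exp(E)V_y)/\rho_{\epsilon,x}(U_y),\qquad E\subset\fq_y(r_y),
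\]
defines a probability measure on $\fm$. For the other $\epsilon$ let $\kappa_{\epsilon,x}$ be the Dirac mass at a fixed non-zero vector.
Below $\epsilon$ tends to $0$ along a sequence.

\begin{claim}
For every $\delta>0$, the function $x\mapsto\kappa_{\epsilon,x}\{\|u\|\ge\delta\}$ tends to $0$ in measure.
\end{claim}

It is enough to prove this on each $X_y$. Put $A=\exp\{u\in\fq_y\mid\delta\le\|u\|\le r_y\}\,V_y$.
There is a bounded symmetric open neighborhood $O$ of $e$ in $M$ with
\[
	O^2\subset U_y,\qquad O^2A\cap H_y=\emptyset .
\]
In the local case this follows from compactness, and in the geometric case one takes a small congruence subgroup.
For $m_0\in M$ consider the measures
\[
	\tau=\tilde\mu_y(\,\cdot\times m_0O),\qquad \sigma=\tilde\mu_y(\,\cdot\times m_0OA).
\]
By the first claim they are mutually singular.
If $m(x)\in m_0O$, then $m_0O\subset m(x)U_y$ and $m(x)A\subset m_0OA$. Hence for small $\epsilon$
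\[
	\kappa_{\epsilon,x}\{\|u\|\ge\delta\}\le\sigma(B_\epsilon(w(x)))/\tau(B_\epsilon(w(x))).
\]
On the set $\{m(x)\in m_0O\}$ the distribution of $w(x)$ is dominated by $\tau$, and countably many such sets cover $X_y$.
The claim follows from Lemma~\ref{lem:singular}.

\begin{claim}
For every $q\in Q$, the total variation distance between $\kappa_{\epsilon,qx}$ and $\Ad(a(q,y(x)))\kappa_{\epsilon,x}$ tends to $0$ in measure.
\end{claim}

Fix $y$ and write $g=a(q,y)$. Choose $0<\delta\le r_y$ so that $\Ad(g)\fq_y(\delta)\subset\fq_{qy}(r_{qy})$
and $\exp(\Ad(g)u)=g\exp(u)g^{-1}$ for $u\in\fq_y(\delta)$. Let $E\subset\fq_y(\delta)$.
By Lemma~\ref{lem:slice}, $A\mapsto\rho_{\epsilon,x}(\exp(E)A)$ is a right invariant measure on $H_y$.
For small $\epsilon$ it is finite on $V_y$, so it is a multiple of the right Haar measure. Using \eqref{eq:rho} we get
\[
	\rho_{\epsilon,qx}\bigl(\exp(\Ad(g)E)V_{qy}\bigr)=\rho_{\epsilon,x}\bigl(\exp(E)\,g^{-1}V_{qy}\,g\bigr)
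	=\alpha\cdot\rho_{\epsilon,x}(\exp(E)V_y),
\]
where $\alpha>0$ does not depend on $E$.
Thus the two probability measures in the claim are proportional on $\Ad(g)\fq_y(\delta)$, which is a neighborhood of $0$ in $\fq_{qy}$.
By the previous claim, the mass that each of them gives to this neighborhood tends to $1$ in measure. The claim follows.

\medskip

Suppose now that $\kappa_{\epsilon,x}(\{0\})=0$ for almost every $x$ and every $\epsilon$ in our sequence.
Sending a non-zero vector of $\fm$ to its first non-zero coordinate gives an $M$-equivariant map
$\fm\setminus\{0\}\to\bigsqcup_v\Sigma_v$, where $\Sigma_v$ is the compact space attached to $\bfG_v$ in \S\ref{sec:prelim}.
Push the measures $\kappa_{\epsilon,x}$ forward, and take a weak-$*$ limit point of the resulting maps $X\to\Prob(\bigsqcup_v\Sigma_v)$.
By the last claim it is $Q$-equivariant.
Averaging over the components $X_y$, we get a $Q$-equivariant map $Y\to\Prob(\bigsqcup_v\Sigma_v)$.
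Since $Y$ is ergodic, the mass of each $\Sigma_v$ is constant, and we get an equivariant map $Y\to\Prob(\Sigma_v)$ for some $v$.
By Proposition~\ref{prop:sigma}, with $B$ a point, $a_v$ is bounded. This is a contradiction.

So for a set of $y$ of positive measure there is $m_y\in M$ with $\tilde\mu_y(\cW\times m_yH_y)>0$.
This set is $Q$-invariant by \eqref{eq:equivariance}, hence conull, and $m_y$ may be selected measurably.
The set $\{x\in X_y\mid m(x)\in\Lambda m_yH_y\}$ then has positive measure in $X_y$.
It is $P$-invariant, because $m(px)=c(p,x)m(x)$. Hence it is conull.
\end{proof}

We record what happens when $P$ also acts non-trivially. Put
\[
	\Delta_x=\{\lambda\in\Lambda\mid\lambda\, m(x)H_{y(x)}=m(x)H_{y(x)}\}.
\]
This is a $c$-equivariant field of subgroups of $\Lambda$.

\begin{lemma}\label{lem:large}
Assume that some coordinate of $b$ is unbounded. Then $\Delta_x\ne\{e\}$ almost everywhere.
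Moreover, if $M''$ is a subproduct of $M$ into which $\Lambda$ injects, then it is not the case that $H_y$ has countable image in $M''$ for almost every $y$.
\end{lemma}

\begin{proof}
Over $X$, the cocycle $b$ is cohomologous to the image of $c|_P$ in $L$.
By Lemma~\ref{lem:bounded}(2), $c|_P$ is therefore not a coboundary.

By Proposition~\ref{prop:rigidity}, after multiplying $\Phi$ by a $\Lambda$-valued function and changing $c$ accordingly,
we may assume that $m(x)\in m_yH_y$ for $x\in X_y$. Then $c(p,x)\in\Delta_x$ for all $p\in P$.
So $\Delta_x$ is non-trivial on a set of positive measure, and by ergodicity almost everywhere.

If the image of $H_y$ in $M''$ is countable, then the projection $m''(x)$ of $m(x)$ takes countably many values on $X_y$.
By $P$-ergodicity they lie in a single $\Lambda$-orbit, which is free.
So $m''(x)=\lambda(x)n_{y(x)}$ for measurable maps $\lambda:X\to\Lambda$ and $n:Y\to M''$.
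Then $c(p,x)=\lambda(px)\lambda(x)^{-1}$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In a basis of $\fg(K)$, the matrix entries of $\Lambda$ lie in a finitely generated subring $R\subset K$.
This is our only use of finite generation.
By \emph{reducing} $\Lambda$ we mean replacing $c$ by a cohomologous cocycle, and $\Lambda$ by a subgroup containing its values.
The cocycle stays Zariski dense. The group $\Lambda$ is always Zariski dense in $\bfG$:
if it lay in a proper algebraic subgroup $\mathbf H$, the constant map to $\bfG/\mathbf H$ would contradict Definition~\ref{def:main}.

Suppose that $c$ is bounded at a discrete valuation $v$.
The unit balls of an equivariant field of ultrametric norms give an equivariant map to the countable set of $\cO_v$-lattices.
So we may reduce $\Lambda$ to a group which is bounded at $v$.

\subsection*{The common setting}
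Twice below we shall have a finite non-empty set $A$ of places at which $c$ is non-elementary, with completions all local or all geometric,
and a $c$-equivariant map from $X$ to a symmetric space $D$.
Write $G_v$ for the group of points over the completion at $v$.
Theorem~\ref{thm:splitting} gives a partition $A=S_1\sqcup\dots\sqcup S_n$, cocycles $a_i:T_i\times Y_i\to G_{S_i}$ with non-elementary coordinates,
and a map $\Phi:X\to G_A\times D$ with
\begin{equation}\label{eq:Phi}
	\Phi(tx)=c(t,x)\,\Phi(x)\prod_i a_i(t_i,y_i(x))^{-1}.
\end{equation}
The group $\Lambda$ acts freely on $G_A\times D$, and in both cases its orbits will be closed and discrete.

If $A=S_i$ for some $i$, then alternative (1) holds.
Indeed, changing $c$ within its class, we may assume that $\Phi$ takes values in a Borel transversal for the $\Lambda$-orbits.
Then \eqref{eq:Phi} forces $c(t,x)=e$ for $t\in T_i'$, so $c$ descends to $T_i\times Y_i$.

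Otherwise at least two of the sets $S_i$ are non-empty. For each non-empty $S_i$ we will then apply \S\ref{sec:rigidity} with
\begin{equation}\label{eq:choice}
	Q=T_i,\qquad P=T_i',\qquad M=G_{S_i},\qquad L=G_{A\setminus S_i},\qquad a=a_i,\qquad b=\prod_{j\ne i}a_j .
\end{equation}
Here $Y=Y_i$, and each $Y_j$ with $j\ne i$ is a factor of $Y'$.
The coordinates of $b$ are unbounded by Lemma~\ref{lem:bounded}(2), so Lemma~\ref{lem:large} is available.

From now on we assume that alternative (1) fails.

\begin{claim}
We may reduce $\Lambda$ so that the traces of its elements are algebraic over $\bbQ$.
\end{claim}

\begin{proof}
Let $\mathbf V$ be a normal projective variety over $\bbQ$ with function field $K$.
Each prime divisor of $\mathbf V$ defines a discrete valuation of $K$, trivial on $\bbQ$, whose completion is geometric.
The elements of $R$ have poles along only finitely many prime divisors.
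Reduce $\Lambda$ so that it is bounded at those among them where $c$ is bounded, and let $A$ consist of the remaining ones.

Suppose that $A\ne\emptyset$. If $\lambda\in\Lambda$ ranges in a bounded subset of $G_A$,
the entries of $\lambda-1$ have poles bounded by a fixed divisor, so they lie in a finite dimensional $\bbQ$-vector space.
A valuation which is trivial on $\bbQ$ takes finitely many values on such a space.
Hence if $\lambda$ is moreover close enough to $e$ at one place of $A$, then $\lambda=e$.
It follows that $\Lambda$ is discrete in $G_A$, and that \eqref{eq:discrete} holds whenever $L$ has at least one factor.

We are thus in the common setting, with $D$ a point. As (1) fails, we may make the choice \eqref{eq:choice}.
The groups $H_y$ are countable by Lemma~\ref{lem:slice}, contrary to Lemma~\ref{lem:large}.

Therefore $A=\emptyset$, and $\Lambda$ is bounded at every prime divisor of $\mathbf V$.
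Its traces have no poles, so they are algebraic.
\end{proof}

The traces now generate a number field $F\subset K$.
Reduce $\Lambda$ so that $[F:\bbQ]$ is minimal; further reductions will not change $F$.
By Vinberg's theorem \cite{Vinberg}, a Zariski dense subgroup of a simple group is defined over its adjoint trace field:
there is an $F$-form $\bfG_0$ of $\bfG$ with $\Lambda<\bfG_0(F)$.
Let $\bfR$ be the restriction of scalars of $\bfG_0$ from $F$ to $\bbQ$. It is $\bbQ$-simple and has trivial center.

\emph{The group $\Lambda$ and all its further reductions are Zariski dense in $\bfR$.}
Indeed, over $\overline\bbQ$ the Zariski closure maps onto each simple factor of $\bfR$.
If it were proper, two factors would be linked by an isomorphism, and two distinct embeddings of $F$ would agree on all traces.

The ring $R\cap F$ lies in the ring $\cO_S$ of $S$-integers, for a finite set $S$ of places containing the archimedean ones.
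To see this, map the finitely generated $F$-algebra $F[R]$ onto a finite extension of $F$.
The trace form on $\operatorname{End}(\fg_0(F))$ is non-degenerate and $\Lambda$ spans this algebra.
So the $\cO_S$-span of $\Lambda$ is a finitely generated module, and $\Lambda$ lies in an $S$-arithmetic subgroup of $\bfG_0(F)$.

Every absolute value of $F$ extends to $K$. By Definition~\ref{def:main} and Lemma~\ref{lem:bounded}(1),
$c$ is therefore bounded or non-elementary at each place of $F$, and non-elementary at some place of $S$.
Reduce $\Lambda$ so that it is bounded at the non-archimedean places of $S$ where $c$ is bounded, and remove these places from $S$.
The group $\Lambda$ still lies in an $S$-arithmetic subgroup, so it is discrete in $G_S$.

Write $S=S_0\sqcup A$, where $A\ne\emptyset$ is the set of places at which $c$ is non-elementary. Then $S_0$ consists of archimedean places.
Let $D=G_{S_0}/C$, with base point $o$, and let $E$ be a set of positive measure with bounded returns at all places of $S_0$.
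The circumcenter of $\{c(t,x)^{-1}o\mid tx\in E\}$ is a $c$-equivariant map $X\to D$.
The action of $\Lambda$ on $G_A\times D=G_S/C$ is proper, so we are again in the common setting and \eqref{eq:discrete} holds.
As (1) fails, at least two of the $S_i$ are non-empty.

\begin{claim}
For every non-empty $S_i$, the groups $H_y$ given by the choice \eqref{eq:choice} contain $G_{S_i}^+$.
\end{claim}

\begin{proof}
The Zariski closure of $\Delta_x$ is a $c$-equivariant map from $X$ to the countable set of $\bbQ$-subgroups of $\bfR$.
Each of its essential values is thus normalized by a reduction of $\Lambda$, and so it is normal in $\bfR$.
By Lemma~\ref{lem:large} it is non-trivial. Hence $\Delta_x$ is Zariski dense in $\bfR$.

The group $\Delta_x$ normalizes $\Ad(m(x))\fh_y$, so $\fh_y$ is an ideal.
That is, $\fh_y=\bigoplus_{v\in S'}\fg_0(F_v)$ for a subset $S'\subset S_i$, which is constant by ergodicity.
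An open subgroup of $H_y$ then lies in $G_{S'}$, so the image of $H_y$ in $G_{S_i\setminus S'}$ is countable.
Since $\Lambda$ injects in every $G_v$, Lemma~\ref{lem:large} gives $S'=S_i$.

Thus $H_y\cap G_v$ is open in $G_v$ for every $v\in S_i$. For archimedean $v$ it contains $G_v^+$.
Let $v$ be non-archimedean. By a theorem of Tits, an open subgroup of $G_v$ is compact or contains $G_v^+$; see \cite{Prasad}.
As $G_v^+$ is simple and non-compact, it follows that compact open subgroups have compact normalizers.
There are only countably many compact open subgroups.
So if the equivariant field $H_y\cap G_v$ consisted of compact groups, the $v$-coordinate of $a_i$ would be bounded.
By ergodicity, $H_y\cap G_v$ contains $G_v^+$ almost everywhere.
\end{proof}

Let $\nu$ be the conditional distribution of $\Lambda\Phi(x)\in\Lambda\backslash G_S/C$ given a typical value of $(y_1,\dots,y_n)$.
For each $i$ this tuple is a function of $(y,y')$, in the notation of \eqref{eq:choice}.
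By the claim, $\nu$ is therefore invariant under $G_A^+$.
Let $\tilde\nu$ be its lift to a Radon measure on $G_S$ which is left $\Lambda$-invariant and right $C$-invariant.

\begin{claim}
The measure $\tilde\nu$ is invariant under $G_S^+$.
\end{claim}

\begin{proof}
As $G_A^+$ is open and normal in the unimodular direct factor $G_A$, right invariance under it is the same as left invariance.
Let $\Lambda'<\Lambda$ be the finite index subgroup which projects into $G_A^+$.
Then $\tilde\nu$ is left invariant under the closure of the projection of $\Lambda'$ to $G_{S_0}$.
By Zariski density in $\bfR$, the Lie algebra of this closure is an ideal.
Let $S''\subset S_0$ be the set of places which it omits. The image of $\Lambda$ in $G_{S''}$ is discrete.
If $S''\ne\emptyset$, the returns of $c$ to $E$ form a finite subset of $\Lambda$.
Then $c$ is bounded at every place, which is false. So the closure contains $G_{S_0}^+$.
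\end{proof}

Hence $\Lambda\backslash G_S$ carries a $G_S^+$-invariant probability measure projecting to $\nu$.
In particular $\Lambda$ is a lattice in $G_S$, so it has finite index in the $S$-arithmetic subgroup containing it.
Taking $\Lambda_0$ and $c_0$ to be the reduced group and cocycle, we obtain alternative (2) from \eqref{eq:Phi}. \qed

%%%%%%%%%%%%%%%%

\section{Proofs of Theorem~\ref{thm:measure}, and Corollaries~\ref{cor:cofinite}, \ref{cor:ME}, \ref{cor:lattice}}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Lift $\phi$ to a map $\Phi=(\Phi_1,\dots,\Phi_n):X\to\prod M_i$. This defines a cocycle $c$ with values in $\Lambda$.
For each $i$ apply \S\ref{sec:rigidity} with $Q=T_i$, $P=T_i'$, $M=M_i$, $L=\prod_{j\ne i}M_j$ and $D$ a point,
and denote the resulting groups by $H_i(y_i)$. Their Lie algebras are described by Lemma~\ref{lem:slice}.
The conditional distribution of $\phi$ given $(y_1,\dots,y_n)$ is invariant under $H=\prod H_i(y_i)$.
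By Proposition~\ref{prop:rigidity}, once $y_i$ is given, $\Phi_i(x)$ lies in countably many cosets of $H_i(y_i)$.
So the conditional distribution is carried by countably many $H$-orbits.
The conditional mass of the orbit through $\phi(x)$ is a positive $T$-invariant function of $x$.
It is therefore constant, and the number of orbits is finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
The Lie algebra of $H_i(y_i)$ is an equivariant field of real subspaces.
As $a_i$ is non-elementary, it is almost everywhere zero or almost everywhere the whole Lie algebra.
In the first case $H_i(y_i)$ is countable, contrary to Lemma~\ref{lem:large}.
So $\Lambda\backslash\prod M_i$ carries a probability measure invariant under the identity component.
\end{proof}

\begin{lemma}\label{lem:cofinite}
If $\Lambda<\bfG(K)$ is finitely generated and Zariski dense, then every cofinite cocycle $c:T\times X\to\Lambda$ is Zariski dense.
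If $c$ is cohomologous to a cocycle with values in $\Lambda_0<\Lambda$, then $\Lambda_0$ has finite index.
\end{lemma}

\begin{proof}
An equivariant map $f$ from $X$ to a $\Lambda$-space $V$ gives the $T$-invariant map $(x,\lambda)\mapsto\lambda^{-1}f(x)$.
This is a $\Lambda$-map on the Mackey range, so $V$ carries a $\Lambda$-invariant probability measure.
Taking $V=\Lambda/\Lambda_0$ proves the second assertion.

Let $k$ be a completion of $K$. If $\Lambda$ is bounded in $\bfG(k)$, so is $c$.
Suppose that $\Lambda$ is unbounded; this happens for at least one $k$, by \cite[Lemma~7.4]{BF}.
Then $\Lambda$ preserves no probability measure on the space of norms, since a bounded set of norms of mass greater than $1/2$ would meet all its translates.
So $c$ is unbounded.
By \cite[Proposition~1.9]{BDL}, a probability measure on the $k$-points of a $k$-$\bfG$-variety which is invariant under an unbounded Zariski dense
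subgroup of the simple group $\bfG(k)$ is carried by the $\bfG$-fixed points.
So $c$ is non-elementary over $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cofinite}]
By Lemma~\ref{lem:cofinite}, Theorem~\ref{thm:main} applies, and in its second alternative $\Lambda_0$ has finite index in $\Lambda$.
The groups $G_v$ with $v\notin S_0$ are non-compact, so $\Lambda_0$ is arithmetic of product type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ME}]
A measure embedding of a product of two infinite countable groups does not come from one factor.
Otherwise the other factor would preserve a subset of $X\times\Lambda$ of finite positive measure,
which is impossible for a free action of an infinite group with a fundamental domain.
The ``if'' part of (1) now follows from Theorem~\ref{thm:main}.
The cocycle of an ergodic measure equivalence coupling is a cofinite measure embedding,
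so the ``if'' part of (2) follows from Corollary~\ref{cor:cofinite}.

Conversely, an arithmetic group of product type is finitely generated, Zariski dense,
and commensurable with a lattice in a product $G_{S'}\times G_{S''}$ of two non-compact groups.
Each of these two groups contains a cocompact lattice \cite{BH}, and our group is measure equivalent to the product of these lattices.
The corresponding measure embedding is Zariski dense by Lemma~\ref{lem:cofinite}. This gives both ``only if'' parts.
\end{proof}

\end{document}
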